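# Two-sided Wolff estimates for sign-changing data: the Neumann problem and the Wiener criterion in metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the variational Neumann problem of Malý and Shanmugalingam for the $p$-energy on a metric measure space, with signed measure data $\nu$. For all $1<p<\infty$, we prove that every solution with median zero satisfies
$$cW^{\nu^+}-CW^{\nu^-}\le u\le CW^{\nu^+}-cW^{\nu^-}$$
up to the boundary, where $W$ is the Wolff potential. We obtain sharp criteria for boundedness, continuity and Hölder continuity that remain valid where the data change sign. The proof needs no Euler–Lagrange equation. As a further consequence, we prove the necessity part of the Wiener criterion for $p$-harmonic functions defined by upper gradients.

## 1. Introduction

### 1.1 Setting

Fix $1<p<\infty$. Throughout, $(Y,d,\mu)$ is a *PI space*: a complete metric space, with more than one point, carrying a doubling measure and supporting a $p$-Poincaré inequality. We use the notation of [BB]. Thus $N^{1,p}$ is the Newtonian space, $g_v$ is the minimal $p$-weak upper gradient of $v$, and "q.e." means outside a set of $p$-capacity zero. A finite signed Borel measure $\nu=\nu^+-\nu^-$ is *diffuse* if $|\nu|$ vanishes on such sets.

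We treat two energies at once. Either $\Gamma v=g_v$, or $\Gamma v=|\nabla v|$ for a fixed Cheeger gradient, in which case $\Gamma v$ is comparable to $g_v$.

Let $G\subset Y$ be open and let $\nu$ be diffuse. A function $u\in N^{1,p}(G)$ is a *minimizer with data $\nu$ in $G$* if
$$\int\varphi\,d\nu\le\frac1p\int_G\big(\Gamma(u+\varphi)^p-(\Gamma u)^p\big)\,d\mu \tag{1.1}$$
for every bounded $\varphi\in N^{1,p}(Y)$ with compact support in $G$. If $Y$ is compact and $G=Y$, we call $u$ a *Neumann solution*. Constant test functions then force $\nu(Y)=0$.

Malý and Shanmugalingam [MS] minimize
$$\int_\Omega g_v^p\,d\mu+\int_{\partial\Omega}Tv\,f\,dP_\Omega$$
on a bounded domain $\Omega$. Here $f$ is bounded, $T$ is the trace, and the perimeter measure $P_\Omega$ has codimension one. Under their hypotheses, $Y=\overline\Omega$ with the measure $\mu|_\Omega$ is a compact PI space. Their minimizers are Neumann solutions with $\Gamma v=g_v$ and $\nu=-fP_\Omega/p$ (see Remark 5.3).

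### 1.2 Previous results

**The Neumann problem.** Existence and boundedness were proved in [MS]. For Ahlfors regular $\mu$ and a restricted range of $p$, that paper also proves continuity at almost every boundary point, and at points near which $f$ has one sign. It leaves Hölder continuity and uniqueness open.

For the Cheeger energy, Capogna, Kline, Korte, Shanmugalingam and Snipes [CKKSS] proved Hölder continuity when $f\in L^s$ with $s$ above a critical exponent $s_0$. The best result I know is that of Capogna, Gibara, Korte and Shanmugalingam [CGKS], also for the Cheeger energy. Let $\tau$ be the Hölder exponent of $p$-harmonic functions. They show that a Morrey condition on $|\nu|$ gives the sharp Hölder exponent $\beta$ whenever $\beta<\tau$. They prove the converse where the data have one sign, and they note that their method does not reach $\tau$.

**Potential estimates.** For $\nu\ge0$ in $\mathbb R^n$, two-sided Wolff estimates are due to Kilpeläinen and Malý [KM]. Versions for the Cheeger energy are in [BMS, H18]. For signed data, the known Euclidean estimates bound $u_\pm$ from above by potentials; see for instance [H16].

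**The Wiener criterion.** In PI spaces, sufficiency was proved in [BMS, B08]. Necessity was known for the Cheeger energy [B06]. For upper gradients, a weaker necessary condition was proved in [B09]. The full criterion is recorded as open in [BBL, BH] and, in November 2025, in [BBM].

### 1.3 Results

For a positive measure $\lambda$, put
$$W^\lambda(x,R)=\int_0^R\Big(\frac{r^p\lambda(B(x,r))}{\mu(B(x,r))}\Big)^{1/(p-1)}\frac{dr}{r},\qquad W^\pm=W^{\nu^\pm}.$$
If $Y$ is compact, put $D=\operatorname{diam}Y$ and $W^\lambda(x)=W^\lambda(x,2D)$. For $s>0$, write
$$\|v\|_{s,B}=\Big(\frac1{\mu(B)}\int_B|v|^s\,d\mu\Big)^{1/s}.$$
We denote by $u^*(x)\in[-\infty,\infty]$ the approximate limit of $u$ at $x$, so $u^*=u$ a.e. Oscillations are essential oscillations. A constant is *structural* if it depends only on $p$, the doubling and Poincaré constants, and the constant comparing $\Gamma v$ with $g_v$.

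**Theorem 1.** *Let $u$ be a Neumann solution with data $\nu$, and let $m$ be a median of $u$ on $Y$. At every $x\in Y$ where at least one of $W^+(x)$ and $W^-(x)$ is finite, $u^*(x)$ exists and*
$$c\,W^+(x)-C\,W^-(x)\le u^*(x)-m\le C\,W^+(x)-c\,W^-(x).$$
*The constants $c,C>0$ are structural.*

This follows from a local estimate, valid in every PI space.

**Theorem 2.** *There are structural constants $\gamma\in(p-1,p)$, $L>1$ and $c,C>0$ with the following property. Let $u$ be a minimizer with data $\nu$ in $B(x,R)$, and suppose that $W^+(x,R)<\infty$. Then $u^*(x)\in[-\infty,\infty)$ exists, and for every $l\in\mathbb R$,*
$$u^*(x)\le l+C\|(u-l)_+\|_{\gamma,B(x,R)}+C\,W^+(x,R)-c\,W^-(x,R/L). \tag{1.2}$$
*If also $W^-(x,R)<\infty$, then $u^*(x)$ is finite and $\|u-u^*(x)\|_{\gamma,B(x,r)}\to0$ as $r\to0$.*

The main new feature is the last term of (1.2): the negative part of the data pushes $u$ down by its full Wolff potential, up to a constant factor, even in the presence of a positive part. To my knowledge this is new for $p\ne2$ even in $\mathbb R^n$.

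For the regularity results, let $Y$ be compact. Let $\tau\in(0,1]$ be any exponent for which there is a constant $C_\tau$ such that
$$\operatorname{osc}_{B(x,\rho)}h\le C_\tau(\rho/r)^\tau\operatorname{osc}_{B(x,r)}h,\qquad 0<\rho\le r\le D/10, \tag{1.3}$$
for all $x$ and all minimizers $h$ with zero data in $B(x,r)$. Such exponents exist by [KS]. Put
$$\omega^\pm(x,r)=\sup_{y\in B(x,r)}W^\pm(y,r).$$

**Theorem 3.**

(a) *If $\nu$ is a finite signed Borel measure with $\nu(Y)=0$ and $W^\pm$ bounded, then $\nu$ is diffuse and a Neumann solution exists.*

(b) *Let $u$ be a Neumann solution, let $x\in Y$, and let $0<\beta<\tau$. In each row below, any two statements imply the third. Limits are taken as $r\to0$.*

| Solution | Positive part | Negative part |
|---|---|---|
| $u\in L^\infty(Y)$ | $\sup_YW^+<\infty$ | $\sup_YW^-<\infty$ |
| $\operatorname{osc}_{B(x,r)}u\to0$ | $\omega^+(x,r)\to0$ | $\omega^-(x,r)\to0$ |
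| $\operatorname{osc}_{B(x,r)}u=O(r^\beta)$ | $\omega^+(x,r)=O(r^\beta)$ | $\omega^-(x,r)=O(r^\beta)$ |

(c) *If $\omega^\pm(x,r)=O(r^\beta)$ for some $\beta>\tau$, then $\operatorname{osc}_{B(x,r)}u=O(r^\tau|\log r|^A)$ for some $A<\infty$.*

*The third row of (b), and part (c), also hold with all bounds uniform in $x$.*

Thus, once one part of the data satisfies the relevant condition, the same condition on the other part is necessary and sufficient.

Now let $Y=\overline\Omega$. Suppose that $\sigma$ is a finite measure on $\partial\Omega$ and that, for some $0<\Theta<p$ and $Q>\Theta$,
$$\sigma(B(x,r))\le Cr^{-\Theta}\mu(B(x,r)),\qquad \mu(B(x,r))\ge cr^Q\qquad(x\in\partial\Omega,\ 0<r\le2D).$$
Put $s_0=(Q-\Theta)/(p-\Theta)$.

**Corollary 4.** *Let $\nu=f\sigma$ with $\int f\,d\sigma=0$. In both cases below, Neumann solutions exist and the conclusion holds for each of them.*

(i) *Let $f\in L^{s,\infty}(\sigma)$ with $\max\{1,s_0\}<s\le\infty$, and put*
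$$\beta=\frac{p-\Theta-(Q-\Theta)/s}{p-1}.$$
*If $\beta<\tau$, then $u^*\in C^{0,\beta}(\overline\Omega)$. If $\beta\ge\tau$, then $u^*\in C^{0,\alpha}(\overline\Omega)$ for all $\alpha<\tau$. If $\beta>\tau$, then $u^*$ has modulus of continuity $O(r^\tau|\log r|^A)$.*

(ii) *If $Q>p$ and $f$ belongs to the Lorentz space $L^{s_0,1/(p-1)}(\sigma)$, then $u^*\in C(\overline\Omega)$.*

The setting of [MS] is the case $\Theta=1$, $s=\infty$, $\beta=1$. So all solutions of their problem are Hölder continuous on $\overline\Omega$, for every $p$, without Ahlfors regularity or a sign condition. Section 7 shows that these solutions need not be unique modulo constants, and that the index $1/(p-1)$ in (ii) is optimal.

For the Cheeger energy, Theorem 3 goes beyond [CGKS] by treating boundedness and continuity down to the critical case, by giving converses for sign-changing data, and by reducing the loss at $\tau$ to a logarithm. I do not know whether that logarithm can be removed.

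Finally, let $Y$ be any PI space, and let $G\subset Y$ be bounded and open with complement of positive capacity. For Lipschitz $\psi$, let $H_G\psi$ be the unique minimizer of $\int_Gg_v^p\,d\mu$ in $\psi+N_0^{1,p}(G)$, taken continuous in $G$. A point $x_0\in\partial G$ is *regular* if $H_G\psi(y)\to\psi(x_0)$ as $G\ni y\to x_0$, for all such $\psi$.

**Theorem 5 (Wiener criterion).** *Write $B_r=B(x_0,r)$. The point $x_0\in\partial G$ is regular if and only if*
$$\chi(\rho):=\int_0^\rho\Big(\frac{r^p\operatorname{cap}_p(B_r\setminus G,B_{2r})}{\mu(B_r)}\Big)^{1/(p-1)}\frac{dr}r=\infty\quad\text{for all small }\rho>0.$$

## 2. Preliminaries

We use the following standard facts; see [BB, Chapters 1, 2, 4–6] and [HKST].

**(P1)** The space $Y$ is proper. Its length metric is geodesic, is bi-Lipschitz equivalent to $d$ with a structural constant, and gives the same upper gradients. In a geodesic PI space there is a structural $\kappa>1$ such that
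$$\|v-v_B\|_{\kappa p,B}\le Cr\|g_v\|_{p,B}$$
for all balls $B$ of radius $r$. Consequently, if $v$ vanishes on a subset of $B$ of measure at least $\theta\mu(B)$, then
$$\|v\|_{\kappa p,B}\le C\theta^{-1}r\|g_v\|_{p,B}. \tag{2.1}$$

**(P2)** The space $N^{1,p}(Y)$ is reflexive, and compactly supported Lipschitz functions are dense in it. Convergent sequences have q.e. convergent subsequences. Newtonian functions that agree a.e. agree q.e., and they have Lebesgue points q.e. The Sobolev capacity is an outer capacity. Sobolev and variational capacities of compact sets can be computed with compactly supported Lipschitz functions.

**(P3)** If $B$ has sufficiently small radius $r$ and $v\in N_0^{1,p}(B)$, then $\|v\|_{p,B}\le Cr\|g_v\|_{p,B}$.

Given a centre $x$, the *$(\rho,\rho')$-cutoff* is
$$\zeta=\min\{1,(\rho'-d(x,\cdot))_+/(\rho'-\rho)\}.$$
It satisfies $g_\zeta\le(\rho'-\rho)^{-1}\mathbf 1_{B(x,\rho')}$.

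Call $\Phi:\mathbb R\to\mathbb R$ *admissible* if it is bounded, nondecreasing, Lipschitz, and $C^1$ outside a finite set. On that set put $\Phi'=0$. Recall that $g_u=0$ a.e. on each level set of $u$.

The next lemma replaces the Euler–Lagrange equation. Variations of this kind appear in [BM, GM].

**Lemma 2.1.** *Let $u$ be a minimizer with data $\nu$ in $G$, and put $g=g_u$. If $\Phi$ is admissible and $\eta\ge0$ is Lipschitz with compact support in $G$, then*
$$\Lambda^{-1}\int\eta\,\Phi'(u)g^p\,d\mu\le\Lambda\int|\Phi(u)|\,g^{p-1}g_\eta\,d\mu+\int\eta\,\Phi(u)\,d\nu. \tag{2.2}$$
*Here $\Lambda$ is structural, and $\Lambda=1$ if $\Gamma v=g_v$.*

*Proof.* For the Cheeger energy, test the Euler–Lagrange equation with $\eta\Phi(u)$.

For upper gradients, put $\varphi=-\varepsilon\eta\Phi(u)$, with $\varepsilon>0$ so small that $\varepsilon\eta\Phi'\le1$. Along $p$-almost every curve, $u$ and $\eta$ are absolutely continuous, with derivatives bounded by $g$ and $g_\eta$. The one-variable chain and product rules therefore give
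$$g_{u+\varphi}\le(1-\varepsilon\eta\Phi'(u))\,g+\varepsilon|\Phi(u)|\,g_\eta.$$
Insert this in (1.1), divide by $\varepsilon$, and let $\varepsilon\to0$ using dominated convergence. ∎

The proof of Theorem 2 uses only (2.2). It therefore also applies to Sobolev solutions of $-\operatorname{div}\mathcal A(x,\nabla u)=\nu$ in $\mathbb R^n$ under the usual growth and coercivity conditions, with no monotonicity assumption.

## 3. A one-step inequality

In this section $Y$ is geodesic, $u$ is a minimizer with data $\nu$ in $B=B(x,r)$, $g=g_u$, and $B'=B(x,r/8)$. Fix $\delta\in(0,p-1)$ so small that
$$\gamma:=(1+\delta)(p-1)<\min\{p,q\},\qquad\text{where } q:=\kappa(p-1-\delta).$$
Put
$$a^\pm(B)=\Big(\frac{r^p\nu^\pm(B)}{\mu(B)}\Big)^{1/(p-1)},\qquad E(B)=\inf_{k\in\mathbb R}\|u-k\|_{\gamma,B}.$$

In the next two lemmas, $l\in\mathbb R$ and $t>0$ satisfy
$$\|(u-l)_+\|_{\gamma,B}+a^+(B)\le t. \tag{3.1}$$
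Inequality (2.2) is preserved if we replace $u,d,\mu,\nu$ by
$$\frac{u-l}{t},\qquad \frac dr,\qquad \frac{\mu}{\mu(B)},\qquad \frac{r^p\,\nu}{t^{p-1}\mu(B)}.$$
So in both proofs we assume that $l=0$ and $t=r=\mu(B)=1$. Then $\int_Bu_+^\gamma\,d\mu\le1$ and $\nu^+(B)\le1$. We write $B_\rho=B(x,\rho)$.

The first lemma uses the test function of [KM].

**Lemma 3.1.** *Under (3.1),*
$$\|(u-l)_+\|_{q,B(x,r/2)}\le Ct,\qquad r\,\|g\mathbf 1_{\{u>l\}}\|_{p-1,B(x,r/2)}\le Ct.$$

*Proof.* Let $\zeta$ be the $(\frac12,\frac34)$-cutoff and let $w=1+u_+$. Put
$$A=\int_{\{u>0\}}\zeta^pw^{-1-\delta}g^p\,d\mu<\infty,\qquad F=\int_{\{u>0\}}\zeta^{p-1}g^{p-1}\,d\mu.$$
Inequality (2.2) with $\eta=\zeta^p$ and $\Phi(y)=1-(1+y_+)^{-\delta}$ gives $A\le CF+C$. Hölder's inequality gives
$$F\le A^{(p-1)/p}\Big(\int_Bw^\gamma\,d\mu\Big)^{1/p}\le CA^{(p-1)/p}.$$
Hence $A\le C$ and $F\le C$, which proves the second claim.

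The function $z=w^{(p-1-\delta)/p}$ satisfies $\int_Bz^p\,d\mu\le C$ and $\int_{B_{1/2}}g_z^p\,d\mu\le A$. Since $z^{\kappa p}=w^q$, the first claim follows from (P1). ∎

The second lemma is a weak Harnack inequality that requires no sign on $u$ or $\nu$.

**Lemma 3.2.** *Assume (3.1), and suppose that $\mu(B'\cap\{u\ge l\})\ge\theta\mu(B')$ for some $\theta>0$. Then*
$$E(B')+a^-(B')\le C_\theta\,t,$$
*where $C_\theta$ depends only on $\theta$ and the structural constants.*

*Proof.* Put $w=1+u_-$, where $u_-=\max\{-u,0\}$.

*Step 1: an energy estimate.* Let $0<s\le p-1-\delta$ and $\frac14\le\rho<\rho'\le\frac12$. Put $h=\rho'-\rho$, and let $\zeta$ be the $(\rho,\rho')$-cutoff. Use (2.2) with $\eta=\zeta^p$ and $\Phi(y)=(1+y_-)^{s+1-p}$. Here $0<\Phi\le1$, and $\Phi'(u)\ge\delta w^{s-p}$ on $\{u<0\}$. The finite quantity $A=\int_{\{u<0\}}\zeta^pw^{s-p}g^p\,d\mu$ therefore satisfies
$$A\le\frac Ch\int_{\{u<0\}}\zeta^{p-1}w^{s+1-p}g^{p-1}\,d\mu+\frac Ch\int_{B_{1/2}\cap\{u>0\}}g^{p-1}\,d\mu+C\nu^+(B).$$
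By Hölder's inequality, the first integral is at most $A^{(p-1)/p}(\int_{B_{\rho'}}w^s\,d\mu)^{1/p}$. By Lemma 3.1, the second is at most $C$. Young's inequality and $w\ge1$ now give
$$\int_{B_\rho\cap\{u<0\}}w^{s-p}g^p\,d\mu\le Ch^{-p}\int_{B_{\rho'}}w^s\,d\mu, \tag{3.2}$$
with $C$ independent of $s$.

The function $w^{s/p}-1$ vanishes on $\{u\ge0\}$, and its minimal weak upper gradient is $\frac sp w^{s/p-1}g\mathbf 1_{\{u<0\}}$. So (2.1) and (3.2) yield
$$\|w^{s/p}\|_{\kappa p,B_\rho}\le1+C_\theta\,\frac sh\,\|w^{s/p}\|_{p,B_{\rho'}}. \tag{3.3}$$

*Step 2: iteration from exponent zero.* For $k\ge0$, put
$$s_k=q\kappa^{-k},\qquad\rho_k=\tfrac12-\tfrac14\kappa^{-k/2},\qquad X_k=\|w^{s_k/p}\|_{p,B_{\rho_k}}.$$
Apply (3.3) with $s=s_{k+1}$, $\rho=\rho_k$ and $\rho'=\rho_{k+1}$. Since $s/h\le C\kappa^{-k/2}$, we obtain
$$X_k\le\big(1+C_\theta\,\kappa^{-k/2}X_{k+1}\big)^\kappa. \tag{3.4}$$
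For large $k$, Jensen's inequality gives $1\le X_k^p\le(C\int_Bw\,d\mu)^{s_k}$. Hence $X_k\to1$.

Choose $k_0$, depending only on $\theta$ and the structure, such that $C_\theta\kappa^{-k_0/2}2^\kappa\le1$. For $k\ge k_0$, (3.4) shows that $X_{k+1}\le2^\kappa$ implies $X_k\le2^\kappa$. By downward induction, $X_k\le2^\kappa$ for all $k\ge k_0$. Another $k_0$ applications of (3.4) give $X_0,X_1\le C_\theta$.

In particular, $\int_{B_{1/4}}w^q\,d\mu\le C_\theta$. Together with (3.1), this gives $E(B')\le\|u\|_{\gamma,B'}\le C_\theta$.

*Step 3: the mass of $\nu^-$.* Use (3.2) with $s=s_1=p-1-\delta$, $\rho=\rho_0$ and $\rho'=\rho_1$. By Hölder's inequality,
$$\int_{B_{1/4}\cap\{u<0\}}g^{p-1}\,d\mu\le\Big(\int_{B_{1/4}\cap\{u<0\}}w^{-1-\delta}g^p\,d\mu\Big)^{\frac{p-1}p}\Big(\int_{B_{1/4}}w^\gamma\,d\mu\Big)^{\frac1p}\le C_\theta.$$
With Lemma 3.1, this gives $\int_{B_{1/4}}g^{p-1}\,d\mu\le C_\theta$. Finally, use (2.2) with $\Phi\equiv1$ and $\eta$ the $(\frac18,\frac14)$-cutoff:
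$$\nu^-(B')\le\nu^+(B)+C\int_{B_{1/4}}g^{p-1}\,d\mu\le C_\theta.\qquad∎$$

We combine the two lemmas by means of a relaxed supremum,
$$S_K(B)=\inf_{l\in\mathbb R}\big(l+K\|(u-l)_+\|_{\gamma,B}\big).$$
For $\gamma=1$, this is the formula of Rockafellar and Uryasev [RU] for conditional value-at-risk.

If $m$ is a median of $u$ on $B$ and $l<m$, then $\|(u-l)_+\|_{\gamma,B}\ge2^{-1/\gamma}(m-l)$. Hence
$$S_K(B)\ge m\qquad\text{whenever }K\ge2^{1/\gamma}. \tag{3.5}$$

**Proposition 3.3.** *There is a structural $K_0\ge2^{1/\gamma}$ such that, for every $K\ge K_0$,*
$$S_K(B')+c_K\big(E(B')+a^-(B')\big)\le S_K(B)+K\,a^+(B).$$
*Here $c_K>0$ depends only on $K$ and the structural constants.*

*Proof.* Put $N=E(B')+a^-(B')<\infty$. It suffices to show that
$$S_K(B')+c_KN\le l+Kt \tag{3.6}$$
for all $l\in\mathbb R$ and $t>0$ satisfying (3.1).

By Lemma 3.1 and doubling, $\|(u-l)_+\|_{q,B'}\le C_1t$. Since $(y-Mt)_+^\gamma\le(Mt)^{\gamma-q}y_+^q$, we have
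$$\|(u-l-Mt)_+\|_{\gamma,B'}\le C_1^{q/\gamma}M^{1-q/\gamma}t\le t/4$$
for a structural $M\ge1$. Put $K_0=\max\{4M,2^{1/\gamma}\}$. For $K\ge K_0$, it follows that
$$S_K(B')\le l+Mt+Kt/4\le l+Kt/2. \tag{3.7}$$

Next let $t'\ge t$ and $l'=l-t'$. Then (3.1) holds for the pair $(l',C_2t')$, with $C_2$ structural. Choose $\theta\in(0,1)$ such that
$$KC_1C_2\,\theta^{1/\gamma-1/q}\le\tfrac12,$$
and put $C_3=C_2C_\theta$. There are two alternatives.

1. If $\mu(B'\cap\{u\ge l'\})\ge\theta\mu(B')$, then Lemma 3.2 gives $N\le C_3t'$.
2. Otherwise, Hölder's inequality and Lemma 3.1 give
$$S_K(B')\le l'+K\theta^{1/\gamma-1/q}C_1C_2t'\le l-t'/2.$$

Put $c_K=1/(4C_3)$. If $N\le2C_3t$, then (3.6) follows from (3.7). If $N>2C_3t$, take $t'=N/(2C_3)$. The first alternative is then impossible, and the second gives $S_K(B')+c_KN\le l$. This proves (3.6). ∎

## 4. Proofs of the pointwise estimates

**Proof of Theorem 2.** By (P1) and doubling, passing to the length metric changes only the constants $c,C,L$. So assume that $Y$ is geodesic.

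Put $B_j=B(x,8^{-j}R/2)$ and $E_j=E(B_j)$, and let $m_j$ be a median of $u$ on $B_j$. Doubling gives
$$\sum_{j\ge0}a^+(B_j)\le CW^+(x,R),\qquad W^-(x,R/16)\le C\sum_{j\ge1}a^-(B_j).$$
Summing Proposition 3.3, we find for every $K\ge K_0$ and $J\ge1$ that
$$S_K(B_J)+c_K\sum_{j=1}^J\big(E_j+a^-(B_j)\big)\le S_K(B_0)+CK\,W^+(x,R). \tag{4.1}$$

*Case 1: $\sum E_j<\infty$.* For every real $k$, we have $|m_j-k|\le2^{1/\gamma}\|u-k\|_{\gamma,B_j}$. Therefore $\|u-m_j\|_{\gamma,B_j}\le CE_j$ and $|m_{j+1}-m_j|\le CE_j$. So $m_j$ converges to a finite limit $m_\infty$, and $\|u-m_\infty\|_{\gamma,B(x,r)}\to0$. In particular, $u^*(x)=m_\infty$.

Take $K=K_0$ in (4.1), use (3.5), and let $J\to\infty$. Since $S_{K_0}(B_0)\le l+C\|(u-l)_+\|_{\gamma,B(x,R)}$, we obtain (1.2).

*Case 2: $\sum E_j=\infty$.* By (4.1), $S_K(B_j)\to-\infty$ for every $K\ge K_0$. Fix $b\in\mathbb R$. For large $j$, there is $l_j$ with $l_j+K\|(u-l_j)_+\|_{\gamma,B_j}<b$. Chebyshev's inequality gives
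$$\mu(B_j\cap\{u>b\})\le K^{-\gamma}\mu(B_j).$$
Since $K$ and $b$ are arbitrary, $u^*(x)=-\infty$, and (1.2) holds.

Finally, suppose that also $W^-(x,R)<\infty$. Applying what we have proved to $(-u,-\nu)$ shows that $u^*(x)>-\infty$. So Case 1 occurs. ∎

**Proof of Theorem 1.** Put $a=(D^p\nu^+(Y)/\mu(Y))^{1/(p-1)}$. Since $\nu^+(Y)=\nu^-(Y)$, integration over $D<r<2D$ and over $2D/L<r<2D$ gives, respectively,
$$a\le CW^\pm(x),\qquad W^\pm(x)\le W^\pm(x,2D/L)+Ca. \tag{4.2}$$

For $t>0$, use (2.2) with $\eta\equiv1$ and $\Phi(y)=\min\{(y-m)_+,t\}$. This gives $\int g_{\Phi(u)}^p\,d\mu\le\Lambda t\,\nu^+(Y)$. The function $\Phi(u)$ vanishes on at least half of $Y$. So (2.1), applied on $Y$ in the length metric, gives
$$\frac{\mu(\{u\ge m+t\})}{\mu(Y)}\le C\Big(\frac at\Big)^{\kappa(p-1)}.$$
Since $\gamma<\kappa(p-1)$, it follows that $\|(u-m)_+\|_{\gamma,Y}\le Ca$.

If $W^+(x)<\infty$, the upper bound now follows from (4.2) and Theorem 2 with $R=2D$ and $l=m$. If $W^+(x)=\infty$ and $W^-(x)<\infty$, then $u^*(x)$ exists by Theorem 2 applied to $-u$, and the upper bound is trivial. The lower bound is the upper bound for $(-u,-\nu)$. ∎

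## 5. Existence and regularity

### 5.1 Existence

**Lemma 5.1.** *Let $\lambda$ be a finite positive measure such that $\int|\varphi|\,d\lambda\le A\|\varphi\|_{N^{1,p}}$ for all compactly supported Lipschitz $\varphi$. Then $\lambda$ is diffuse, and the inequality holds on all of $N^{1,p}(Y)$.*

*Proof.* By (P2), $\lambda$ vanishes on compact sets of capacity zero. Inner regularity shows that it is diffuse. Now approximate in norm and q.e. by Lipschitz functions, and apply Fatou's lemma. ∎

For the rest of Section 5, $Y$ is compact. Suppose that $\nu(Y)=0$ and that $v\mapsto\int v\,d\nu$ is continuous on $N^{1,p}(Y)$. Then $\frac1p\int(\Gamma v)^p\,d\mu-\int v\,d\nu$ is convex, continuous, invariant under adding constants, and coercive on functions of mean zero. By reflexivity, it has a minimizer. So Theorem 3(a) follows from the next lemma with $\lambda=|\nu|$.

**Lemma 5.2.** *If $\lambda$ is a finite positive measure with $M:=\sup_YW^\lambda<\infty$, then $\lambda$ satisfies the hypothesis of Lemma 5.1.*

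*Proof.* Put $b=\lambda(Y)/\mu(Y)$. As in (4.2), $(D^pb)^{1/(p-1)}\le CM$. Hence $W^{b\mu}\le CM$ and $W^\lambda(\cdot,4D)\le CM$.

For $0<\varepsilon<D$, let $\lambda_\varepsilon$ be the measure with the bounded $\mu$-density
$$y\mapsto\int_{B(y,\varepsilon)}\frac{d\lambda(z)}{\mu(B(z,\varepsilon))}.$$
It has the same mass as $\lambda$, and it converges weakly to $\lambda$ as $\varepsilon\to0$. Moreover,
$$\lambda_\varepsilon(B(x,r))\le\lambda(B(x,2r))\quad(r\ge\varepsilon),\qquad\frac{\lambda_\varepsilon(B(x,r))}{\mu(B(x,r))}\le C\frac{\lambda(B(x,2\varepsilon))}{\mu(B(x,2\varepsilon))}\quad(r<\varepsilon).$$
Therefore $W^{\lambda_\varepsilon}\le CM$.

The measure $\lambda_\varepsilon-b\mu$ has bounded density and total mass zero, so it has a Neumann solution $u_\varepsilon$ with median zero. By Theorem 1, $\|u_\varepsilon\|_\infty\le CM$. Use (2.2) with $\eta\equiv1$ and with $\Phi$ the identity truncated at $\pm CM$. This gives $\int(\Gamma u_\varepsilon)^p\,d\mu\le CM\lambda(Y)$.

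For Lipschitz $\varphi$, apply (1.1) to $t|\varphi|$, use the subadditivity of $\Gamma$, and let $t\downarrow0$:
$$\int|\varphi|\,d(\lambda_\varepsilon-b\mu)\le\int(\Gamma u_\varepsilon)^{p-1}\,\Gamma\varphi\,d\mu\le C\big(M\lambda(Y)\big)^{(p-1)/p}\|g_\varphi\|_{L^p}.$$
Now let $\varepsilon\to0$. ∎

**Remark 5.3.** In [MS], $\mu|_\Omega$ is doubling and supports a $p$-Poincaré inequality. By [AS, Proposition 7.1], $Y=\overline\Omega$ is then a PI space and $N^{1,p}(\Omega)=N^{1,p}(Y)$. The codimension-one bound makes $W^{P_\Omega}$ bounded, so $P_\Omega$ is diffuse by Lemma 5.2. The trace is defined through Lebesgue points, so $Tv=v$ holds $P_\Omega$-a.e. by (P2). This justifies the identification made in §1.1.

### 5.2 Boundedness, continuity and the converse implications

The first row of Theorem 3(b) follows directly from Theorem 1.

Fix $x$. Write $B_r=B(x,r)$, $U(r)=\operatorname{osc}_{B_r}u$ and $\omega(r)=\omega^+(x,r)+\omega^-(x,r)$.

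For $y\in B_r$, apply Theorem 2 in $B(y,Lr)$ with $l=\operatorname{ess\,sup}_{B_{2Lr}}u$. This gives
$$\omega^-(x,r)\le C\big(U(2Lr)+\omega^+(x,Lr)\big)$$
whenever the right side is finite. The same holds with the signs exchanged. This proves all implications in the second and third rows whose conclusion concerns the data.

If $\omega(r)<\infty$, Theorem 2 applied to $\pm u$ in $B(y,r)$ gives
$$|u^*(y)-l|\le C\|u-l\|_{\gamma,B_{2r}}+C\omega(r)\qquad(y\in B_r,\ l\in\mathbb R). \tag{5.1}$$
If $\omega(r)\to0$, take $l=u^*(x)$. The last assertion of Theorem 2 then shows that $U(r)\to0$. This completes the second row.

### 5.3 Hölder estimates

It remains to prove the direct implication in the third row, and part (c). Both statements, and (1.3) at small scales, are invariant under bi-Lipschitz changes of metric. So assume that $Y$ is geodesic. Constants may now depend on $C_\tau$, $\tau$ and $\beta$.

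Suppose that $\omega(r)\le Hr^\beta$ for $r\le R_0$, where $R_0\le\frac12$ is small. By (5.1) and (P1),
$$U(\rho)\le C\rho\|\Gamma u\|_{p,B_{2\rho}}+C\omega(\rho)<\infty\qquad(\rho\le R_0). \tag{5.2}$$

We also need a Caccioppoli inequality. Let $v$ be a bounded minimizer with data $\lambda$ in $B_{2\rho}$, and let $o=\operatorname{osc}_{B_{2\rho}}v$. Use (2.2) with $\Phi(y)=\min\{(y-\operatorname{ess\,inf}_{B_{2\rho}}v)_+,o\}$ and $\eta=\zeta^p$, where $\zeta$ is the $(\rho,\frac32\rho)$-cutoff. Young's inequality gives
$$\rho^p\|\Gamma v\|_{p,B_\rho}^p\le Co^p+Co\,\frac{\rho^p|\lambda|(B_{2\rho})}{\mu(B_{2\rho})}. \tag{5.3}$$

*Comparison.* Let $R\le R_0$, and put $r=R/4$ and $P=U(R)+\omega(R)$. Let $h$ minimize $\int(\Gamma v)^p\,d\mu$ over $u+N_0^{1,p}(B_r)$. By truncation, we may take $h$ to lie, in $B_r$, between the essential bounds of $u$ on $B_r$. Then $|u-h|\le P$ q.e. and $\operatorname{osc}_{B_r}h\le P$.

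By (5.3) and the minimality of $h$,
$$r\|\Gamma h\|_{p,B_r}\le r\|\Gamma u\|_{p,B_r}\le CP.$$
By (1.1) with $\varphi=h-u$,
$$r^p\big(\|\Gamma u\|_{p,B_r}^p-\|\Gamma h\|_{p,B_r}^p\big)\le pP\,\frac{r^p|\nu|(B_r)}{\mu(B_r)}\le CP\,\omega(R)^{p-1}.$$

For upper gradients, there is no monotonicity inequality with which to estimate $\Gamma(u-h)$. We estimate the scalar difference $\Gamma u-\Gamma h$ instead. For $s,t\ge0$, not both zero, strict convexity and Taylor's formula give
$$\Psi(s,t):=\frac{s^p+t^p}2-\Big(\frac{s+t}2\Big)^p\ge c\,(s+t)^{p-2}(s-t)^2.$$
Distinguishing whether $|s-t|\le\varepsilon(s+t)$ or not, we obtain
$$|s-t|^p\le\varepsilon^p(s+t)^p+C\varepsilon^{-2}\Psi(s,t)\qquad(0<\varepsilon\le1).$$
The function $(u+h)/2$ competes with $h$, and $\Gamma(\frac{u+h}2)\le\frac12(\Gamma u+\Gamma h)$. Hence
$$\int_{B_r}\Psi(\Gamma u,\Gamma h)\,d\mu\le\frac12\int_{B_r}\big((\Gamma u)^p-(\Gamma h)^p\big)\,d\mu.$$
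Combining these estimates gives
$$r^p\|\Gamma u-\Gamma h\|_{p,B_r}^p\le C\varepsilon^pP^p+C\varepsilon^{-2}P\,\omega(R)^{p-1}.$$
Put $b=(p-1)/(p+2)$. Take $\varepsilon=(\omega(R)/P)^b$, or let $\varepsilon\to0$ if $\omega(R)=0$. Then
$$r\|\Gamma u-\Gamma h\|_{p,B_r}\le CP^{1-b}\omega(R)^b.$$

For $\rho\le r/4$, (5.3) and (1.3) give $\rho\|\Gamma h\|_{p,B_{2\rho}}\le C(\rho/R)^\tau P$. Insert the last two bounds in (5.2), and use doubling and $\omega(\rho)\le P^{1-b}\omega(R)^b$. For a structural $n>0$, we get
$$U(\rho)\le C(\rho/R)^\tau P+C(R/\rho)^nP^{1-b}\omega(R)^b. \tag{5.4}$$
This also holds trivially for $r/4<\rho\le R$.

*Iteration.* Put $\alpha=\min\{\beta,\tau\}$ and $\phi(\rho)=\rho^{-\alpha}U(\rho)+H$. Then $P\le R^\alpha\phi(R)$, and (5.4) gives
$$\phi(\rho)\le H+C(\rho/R)^{\tau-\alpha}\phi(R)+C(R/\rho)^{n+1}R^{b(\beta-\alpha)}\phi(R)^{1-b}H^b. \tag{5.5}$$

If $\beta<\tau$, choose $\vartheta\in(0,1)$ with $C\vartheta^{\tau-\beta}\le\frac14$. By Young's inequality, $\phi(\vartheta R)\le\frac12\phi(R)+C'H$. So $\phi(\vartheta^kR_0)$ is bounded in $k$. Since $U$ is monotone, $U(\rho)=O(\rho^\beta)$.

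If $\beta>\tau$, put $\epsilon=b(\beta-\tau)/(n+1)$. Since $H\le\phi(R)$, (5.5) gives
$$\phi(\rho)\le C'\phi(R)\qquad\text{for }R^{1+\epsilon}\le\rho\le R.$$
Iterate along the radii $R_0^{(1+\epsilon)^k}$. A radius $\rho$ is reached in $O(\log|\log\rho|)$ steps, so $\phi(\rho)\le C\phi(R_0)|\log\rho|^A$.

If $H$ and $R_0$ do not depend on $x$, then $W^\pm$ are bounded. Hence $u$ is bounded by Theorem 1, and all the estimates are uniform in $x$. This proves Theorem 3. ∎

### 5.4 Proof of Corollary 4

Let $f^{**}(t)$ be the average over $(0,t)$ of the decreasing rearrangement of $|f|$ with respect to $\sigma$. Suppose that $B=B(x,r)$ meets $\partial\Omega$ and that $r\le2D$. By doubling,
$$\sigma(B)\le t_B:=Cr^{-\Theta}\mu(B),\qquad t_B\ge cr^{Q-\Theta}.$$
Since $|\nu|(B)\le t_Bf^{**}(t_B)$ and $f^{**}$ is nonincreasing,
$$\frac{r^p|\nu|(B)}{\mu(B)}\le Cr^{p-\Theta}f^{**}(cr^{Q-\Theta}).$$
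This is trivial for balls that miss $\partial\Omega$.

In case (i), $f^{**}(t)\le Ct^{-1/s}$, so $\sup_xW^\pm(x,R)\le CR^\beta$. In case (ii), a change of variables gives
$$\sup_xW^\pm(x,R)\le C\int_0^{cR^{Q-\Theta}}\big(t^{1/s_0}f^{**}(t)\big)^{1/(p-1)}\frac{dt}t.$$
Since $s_0>1$, the Lorentz condition makes this integral finite, and it tends to zero with $R$. In both cases, Theorem 3 applies. ∎

## 6. Proof of the Wiener criterion

Sufficiency is proved in [BMS, B08]. We also use that regularity is local: $x_0$ is regular for $G$ if and only if it is regular for $G\cap B_\rho$ [BB06].

For necessity, we follow the strategy of [KM]. The Riesz measure is replaced by a measure obtained from the Hahn–Banach theorem; compare [GM]. Here $\Gamma v=g_v$.

Suppose that $\chi$ is finite for some small radius, so that $\chi(\rho)\to0$ as $\rho\to0$. For small $\rho$, put
$$V=B_{4\rho},\qquad Z=\{y:d(y,x_0)\le\rho\}\setminus G.$$
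Let $\psi$ be the $(\rho,2\rho)$-cutoff centred at $x_0$. Let $u$ be the capacitary potential of $Z$ in $V$. It minimizes $\mathcal E(v)=\frac1p\int g_v^p\,d\mu$ among $v\in N_0^{1,p}(V)$ with $v\ge1$ q.e. on $Z$. We have $0\le u\le1$, $u=1$ q.e. on $Z$, and $u=H_{V\setminus Z}\psi$ a.e. in $V\setminus Z$.

*Step 1: $u$ is a minimizer with measure data.* In $N_0^{1,p}(V)\times\mathbb R$, consider the convex sets
$$\{(\varphi,t):t>\mathcal E(u+\varphi)-\mathcal E(u)\}\quad\text{and}\quad\{(\varphi,t):\varphi\ge0\text{ q.e. on }Z,\ t\le0\}.$$
They are disjoint by the minimality of $u$. The first is open and projects onto $N_0^{1,p}(V)$, and the origin lies in the closure of both. Separating them gives a continuous linear functional $\mathcal L$ on $N_0^{1,p}(V)$ such that
$$\mathcal L(\varphi)\le\mathcal E(u+\varphi)-\mathcal E(u)\ \text{ for all }\varphi,\qquad\mathcal L(\varphi)\ge0\ \text{ if }\varphi\ge0\text{ q.e. on }Z.$$

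In particular, $\mathcal L(\varphi)$ depends only on $\varphi|_Z$. Thus $\varphi|_Z\mapsto\mathcal L(\psi\varphi)$ is a positive functional on the Lipschitz functions on the compact set $Z$. By the Riesz representation theorem, it is given by a finite measure $\nu\ge0$ on $Z$.

By Lemma 5.1 and density, $\nu$ is diffuse and $\mathcal L(\psi\varphi)=\int\varphi\,d\nu$ for all $\varphi\in N^{1,p}(Y)$. For $\varphi\in N_0^{1,p}(V)$, we have $\mathcal L(\varphi)=\mathcal L(\psi\varphi)$. So $u$ is a minimizer with data $\nu$ in $V$.

*Step 2: $\nu$ is dominated by capacity.* Let $F\subset Z$ be compact. Let $\zeta$ be Lipschitz with compact support in $V$, with $0\le\zeta\le1$ and $\zeta=1$ on $F$. Use (2.2) with $\eta=\zeta^p$ and $\Phi(y)=-\min\{1,(1-y)_+\}$. Since $\Phi(u)=0$ holds $\nu$-a.e.,
$$\int\zeta^pg_u^p\,d\mu\le p\int(\zeta g_u)^{p-1}g_\zeta\,d\mu.$$
Hence $\|\zeta g_u\|_{L^p}\le p\|g_\zeta\|_{L^p}$. Now (2.2) with $\Phi\equiv-1$ gives
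$$\nu(F)\le\int\zeta^p\,d\nu\le p\int(\zeta g_u)^{p-1}g_\zeta\,d\mu\le p^p\int g_\zeta^p\,d\mu.$$
By (P2), $\nu(F)\le p^p\operatorname{cap}_p(F,V)$. For $r\le\rho$, it follows that
$$\nu(B_r)\le p^p\operatorname{cap}_p(B_{2r}\setminus G,B_{4r}).$$
Therefore $W^\nu(x_0,\rho)\le C\chi(2\rho)$.

*Step 3: conclusion.* For $\rho<r\le2\rho$,
$$\int g_u^p\,d\mu=\operatorname{cap}_p(Z,V)\le\operatorname{cap}_p(B_r\setminus G,B_{2r}).$$
With (P3), this gives $\|u\|_{p,V}\le C\chi(2\rho)^{(p-1)/p}$. Theorem 2 with $l=0$ now yields
$$u^*(x_0)\le C\chi(2\rho)^{(p-1)/p}+C\chi(2\rho)<\tfrac12$$
for small $\rho$.

So $\{u<\frac12\}$ has density one at $x_0$, and it meets $Z$ in a null set. Hence
$$\liminf_{V\setminus Z\ni y\to x_0}H_{V\setminus Z}\psi(y)\le\tfrac12<1=\psi(x_0).$$
Thus $x_0$ is irregular for $V\setminus Z$. Since $(V\setminus Z)\cap B_\rho=G\cap B_\rho$, it is irregular for $G$. ∎

## 7. Two examples

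**The Lorentz index is optimal.** Let $\Omega$ be the unit cube in $\mathbb R^n$ with $n>p$, and let $\sigma$ be surface measure. Then $s_0=(n-1)/(p-1)$. Let $x_0$ be the centre of a face, and put
$$f(y)=\Big(|y-x_0|\log\frac1{|y-x_0|}\Big)^{1-p}\qquad\text{for }|y-x_0|<\tfrac14.$$
On the rest of $\partial\Omega$, let $f$ be the negative constant for which $\int f\,d\sigma=0$.

Then $f\in L^{s_0,t}(\sigma)$ for every $t>1/(p-1)$. A solution exists, because the exponent dual to the Sobolev trace exponent is $ps_0/n<s_0$. The potential $W^-$ is bounded, while
$$W^+(x_0)\ge c\int_0^{1/4}\frac{dr}{r\log(1/r)}=\infty.$$
By Theorem 1, $u^*(x_0)=+\infty$. So with any larger second index in Corollary 4(ii), even boundedness fails.

**Uniqueness fails for upper gradients.** Give $\mathbb R^2$ the $\ell^1$ metric and Lebesgue measure, so that $g_v=\max\{|\partial_1v|,|\partial_2v|\}$. The square $\Omega=(0,1)^2$ satisfies the hypotheses of [MS]. Let $\nu$ be length measure on its right side minus length measure on its left side. Then
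$$\frac1p\int_\Omega g_v^p\,dx-\int v\,d\nu=\int_\Omega\Big(\frac{g_v^p}p-\partial_1v\Big)dx\ge\frac1p-1,$$
with equality exactly when $\partial_1v=1$ and $|\partial_2v|\le1$ a.e. Hence $x_1+\xi(x_2)$ is a solution for every $1$-Lipschitz function $\xi$. A related nonuniqueness phenomenon for Green functions is studied in [BBEZ].
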